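\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\bd}{\partial_{\infty}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Anosov subgroups of complex symplectic and linear groups]{On Anosov subgroups of complex symplectic and special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
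We prove that if a word hyperbolic group admits a projective Anosov representation into $\Sp_{2m}(\C)$, then every component of its Gromov boundary is planar. Combined with the recent proof of Cannon's conjecture, this shows that the group is virtually a convex cocompact Kleinian group. We also determine all the Anosov conditions in $\Sp_{2m}(\C)$ and $\SL_d(\C)$ which force this conclusion. In particular, Borel Anosov subgroups of $\SL_d(\C)$ are all virtually Kleinian if and only if $d\equiv 2 \pmod 4$, which answers a question of Pozzetti--Tsouvalas.
\end{abstract}

\maketitle

\section{Introduction}

Anosov representations, defined by Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, play in higher rank the role that convex cocompact representations play in rank one. A basic problem is to decide which word hyperbolic groups admit an Anosov representation of a given type into a given Lie group. For several real Lie groups the answer is that only virtually free and virtually surface groups occur \cite{Tso,Dey,DGR,PT,KN}. This paper concerns the complex groups $\Sp_{2m}(\C)$ and $\SL_d(\C)$.

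We call a group \emph{virtually Kleinian} if it has a finite index subgroup isomorphic to a convex cocompact subgroup of $\mathsf{PSL}_2(\C)$, and a space \emph{planar} if it embeds in $S^2$. Pozzetti--Tsouvalas \cite[Thm.~1.2]{PT} showed that if $\Gamma$ has a $1$-Anosov representation into $\Sp_{2m}(\C)$ (see \S\ref{background}), then no proper subset of $\bd\Gamma$ is a $2$-sphere. This leaves open, for instance, all groups whose boundary is a Menger curve. Our first main result identifies the groups that occur, up to finite index.

\begin{theorem}\label{main}
Let $\Gamma$ be a word hyperbolic group with a $1$-Anosov representation into $\Sp_{2m}(\C)$. Then:

\noindent\textup{(i)} $\bd\Gamma$ contains no non-planar finite graph, and each of its connected components is planar;

\noindent\textup{(ii)} $\Gamma$ is virtually Kleinian.

\noindent Conversely, for every $m\geq1$, every virtually Kleinian group has a finite index subgroup with a $1$-Anosov representation into $\Sp_{2m}(\C)$.
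\end{theorem}

The passage from (i) to (ii) uses work of Ha\"issinsky \cite{Hai} and Kapovich--Kleiner \cite{KK}, together with Cannon's conjecture. The latter is proved in the recent preprint \cite{OAI}, which we use as a black box. Only the assertions that certain groups \emph{are} virtually Kleinian depend on it. Part (i) and Theorem \ref{examples} below do not.

Let $G$ be $\SL_d(\C)$, or $\Sp_d(\C)$ with $d$ even. We say that an index $1\leq k\leq \frac d2$ is \emph{symplectic for $G$} if $k$ is odd and either $G=\Sp_d(\C)$ or $d=2k$. Taking exterior powers, as in \cite{PT}, gives the following.

\begin{corollary}\label{ext}
If $k$ is symplectic for $G$, then \textup{(i)} and \textup{(ii)} hold for every word hyperbolic group with a $k$-Anosov representation into $G$.
\end{corollary}

Our second main result says that the remaining indices do not force planarity, even when they are all imposed at once.

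\begin{theorem}\label{examples}
Let $G=\SL_d(\C)$ with $d\geq 3$, or $G=\Sp_d(\C)$ with $d\geq4$ even. There are a word hyperbolic group $\Gamma$ whose boundary contains a non-planar finite graph and a representation $\rho:\Gamma\to G$ which is $k$-Anosov for every $1\leq k\leq\frac d2$ that is not symplectic for $G$.
\end{theorem}

A representation into $\SL_d(\C)$ is \emph{Borel Anosov} if it is $k$-Anosov for all $k$. Pozzetti--Tsouvalas asked whether the domain of such a representation must be virtually Kleinian when $d\geq 4$ \cite[Question~1.6]{PT}. This is the complex version of a question of Sambarino. We obtain the answer in every dimension.

\begin{corollary}\label{dichotomy}
Let $G$ be $\SL_d(\C)$ or $\Sp_d(\C)$ and let $\theta\subset\{1,\ldots,\lfloor \frac d2\rfloor\}$ be non-empty. The word hyperbolic groups with a representation into $G$ that is $k$-Anosov for all $k\in\theta$ are all virtually Kleinian if and only if $\theta$ contains an index which is symplectic for $G$. In particular, the groups with a Borel Anosov representation into $\SL_d(\C)$ are all virtually Kleinian if and only if $d\equiv2\pmod 4$.
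\end{corollary}

The closest earlier classification result is due to Farre--Pozzetti--Viaggi \cite{FPV}. Without using Cannon's conjecture, they proved that groups with a hyperconvex representation into $\mathsf{PSL}_d(\C)$ are virtually Kleinian. In their setting an embedding of the boundary in $\C\mathbb P^1$ is provided by the limit maps \cite{PSW}, and no such map is available in ours. In the opposite direction, Evans--Riestenberg \cite{ER} found transverse spheres of large dimension in certain full flag manifolds. Theorem \ref{examples} requires a non-planar transverse set which is moreover a limit set.

The proof of Theorem \ref{main} also applies to the $(p,p,2p)$-hyperconvex representations of \cite{PSW}, and strengthens \cite[Thm.~1.5(ii)]{PT}. The case $p=1$ of the next statement is covered by \cite{FPV}.

\begin{theorem}\label{hyp}
If $p$ is odd, then \textup{(i)} and \textup{(ii)} hold for every word hyperbolic group with a $(p,p,2p)$-hyperconvex representation into $\mathsf{GL}_d(\C)$.
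\end{theorem}

For Theorem \ref{main} we start from the antisymmetric function on the boundary used in \cite{Tso,PT}, and apply to it the van Kampen--Flores obstruction and a theorem of Claytor. For Theorem \ref{examples} we attach surfaces to a closed surface along five geodesics that cross in a cycle. The gluing is in the spirit of the virtual amalgam theorems of \cite{BC,DKL,DTs}. The main point is to find five half-planes, attached along the sides of a pentagon, whose boundaries are pairwise transverse in the full flag manifold of $\C^4$.

\section{Background}\label{background}

In this section we fix notation, state the results that we quote, and prove some preliminary lemmas.

\subsection{Anosov representations}
For $g\in\SL_d(\C)$ with singular values $\sigma_1(g)\geq\cdots\geq\sigma_d(g)$, set
\begin{equation}\label{gapdef}
\gap_k(g):=\frac{\sigma_k(g)}{\sigma_{k+1}(g)}=\frac{\|\wedge^kg\|^2}{\|\wedge^{k-1}g\|\,\|\wedge^{k+1}g\|}.
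\end{equation}
Note that $\gap_k(g^{-1})=\gap_{d-k}(g)$. A representation $\rho$ of a word hyperbolic group $\Gamma$ is \emph{$k$-Anosov} if $\gap_k(\rho(\gamma))\geq ce^{\mu|\gamma|}$ for some $c,\mu>0$ and all $\gamma\in\Gamma$. Such a representation has finite kernel and is also $(d-k)$-Anosov. By \cite{KP}, it is equivalent to ask that the ratio of the $k$-th and $(k+1)$-st moduli of eigenvalues of $\rho(\gamma)$ grow uniformly exponentially in the stable length of $\gamma$.

From now on, $\theta\subset\{1,\ldots,d-1\}$ is invariant under $k\mapsto d-k$, and \emph{$\theta$-Anosov} means $k$-Anosov for all $k\in\theta$. Two flags $(V^k)_{k\in\theta}$ and $(W^k)_{k\in\theta}$ are \emph{transverse} if $V^k\oplus W^{d-k}=\C^d$ for all $k\in\theta$.

We use the following standard facts \cite{GW,GGKW,BPS}. A $\theta$-Anosov representation has a continuous equivariant limit map $\xi=(\xi^k)_{k\in\theta}$ on $\bd\Gamma$. It sends distinct points to transverse flags and attracting fixed points to attracting flags. The Anosov condition is open, and $\xi$ depends continuously on $\rho$ in the uniform topology. If $\gamma_n\to x\in\bd\Gamma$, the span of the $k$ longest axes of the image of the unit ball under $\rho(\gamma_n)$ converges to $\xi^k(x)$.

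The next lemma is a form of the local-to-global principle of Kapovich--Leeb--Porti \cite{KLP}.

\begin{lemma}\label{local}
Let $\mathcal K\subset\SL_d(\C)$ be compact and let $c,\mu>0$. There are $L\in\mathbb N$ and $c',\mu'>0$ with the following property. If $(A_n)\in\mathcal K^{\mathbb Z}$ satisfies $\gap_k(A_{n+1}\cdots A_{n+l})\geq ce^{\mu l}$ for all $n$ and all $1\leq l\leq L$, then $\gap_k(A_{n+1}\cdots A_{n+l})\geq c'e^{\mu' l}$ for all $n$ and all $l\geq1$.
\end{lemma}

\begin{proof}
The sequences satisfying the hypothesis for a given $L$ form a compact shift-invariant set $\mathcal D_L$, and these sets decrease to a set $\mathcal D_\infty$. By Bochi--Gourmelon \cite[Thm.~A]{BG}, a continuous linear cocycle over a homeomorphism of a compact space has a uniform exponential singular value gap if and only if it has a dominated splitting of the corresponding index. So the tautological cocycle on $\C^d=\R^{2d}$ has a dominated splitting of index $2k$ over $\mathcal D_\infty$. By the cone field criterion, it has one over every compact invariant subset of some neighborhood of $\mathcal D_\infty$. This neighborhood contains $\mathcal D_L$ for large $L$.
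\end{proof}

Deroin--Tholozan \cite{DTh} showed that a non-Fuchsian surface group representation into $\mathsf{PSL}_2(\C)$ is strictly dominated by a Fuchsian one. We will need arbitrarily long chains of dominations near a given Fuchsian representation.

\begin{lemma}\label{chain}
Let $j_0:\Sigma\to\SL_2(\R)$ be a Fuchsian representation of a closed orientable surface group and let $q\geq1$. Every neighborhood of $j_0$ in $\operatorname{Hom}(\Sigma,\SL_2(\C))$ contains quasi-Fuchsian representations $j_1,\ldots,j_q$ whose translation length functions $\lambda_r:\Sigma\to\R$ satisfy, for some $\epsilon>0$,
$$\lambda_{r-1}-\lambda_r\geq\epsilon\lambda_0\quad(1\leq r\leq q),\qquad \lambda_q\geq\tfrac34\lambda_0.$$
\end{lemma}

\begin{proof}
Take a non-constant Weil--Petersson geodesic through $j_0$ and lift it to a real analytic path of representations. The path extends to a holomorphic family $J_z$, $|z|<R$, of quasi-Fuchsian representations. For $\gamma\neq1$ let $f_\gamma(z)=\sum a_nz^n$ be the complex translation length of $J_z(\gamma)$ divided by $\lambda_0(\gamma)$, with the branch chosen so that $a_0=1$. The coefficients are real and $\operatorname{Re}f_\gamma>0$, so $|a_n|\leq2R^{-n}$ by Carath\'eodory's inequality.

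By Wolf's formula \cite[Thm.~1.1]{Wolf}, the second derivative of the length of $\gamma$ at $z=0$ is at least the integral, along its geodesic representative, of the function $-2(\Delta-2)^{-1}|\nu|^2$. Here $\nu\neq0$ is the harmonic Beltrami differential tangent to the path. This function is continuous and, by the strong maximum principle, positive on the surface. Hence $a_2\geq a>0$ with $a$ independent of $\gamma$.

It follows that $\operatorname{Re}f_\gamma(it)=1-a_2t^2+a_4t^4-\cdots$ is at least $\frac34$ and has derivative at most $-at$ on an interval $[0,t_*]$ independent of $\gamma$. Take $j_r=J_{it_r}$ with $0<t_1<\cdots<t_q$ small.
\end{proof}

\subsection{Planar boundaries}
The boundary of a one-ended hyperbolic group is a locally connected continuum without cut points \cite{BM,Bow,Swa}. By Claytor's theorem \cite{Cla}, such a continuum is planar unless it contains a homeomorphic copy of $K_5$ or $K_{3,3}$. We also use the following combination of known results.

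\begin{theorem}[\cite{OAI,KK,Hai}]\label{planar}
A torsion-free one-ended hyperbolic group with planar boundary is virtually Kleinian.
\end{theorem}

Indeed, \cite{OAI} proves that a hyperbolic group with boundary $S^2$ acts properly and cocompactly on $\HH^3$. By \cite[Thm.~5, Cor.~13]{KK}, this implies the theorem when the boundary is a Sierpi\'nski carpet. By \cite[Thm.~1.13, Cor.~1.14]{Hai}, a torsion-free hyperbolic group with planar boundary different from $S^2$ is virtually Kleinian as soon as its quasiconvex subgroups with carpet boundary are. We will also use that a finitely generated group quasi-isometric to a convex cocompact Kleinian group is virtually Kleinian \cite[Thm.~1.1]{Hai}.

A \emph{skew function} on a space $X$ is a continuous map $h:X\times X\to\C$ such that $h(y,x)=-h(x,y)$ for all $x,y$, and $h(x,y)\neq0$ for $x\neq y$. The following is \cite[Prop.~2.2]{PT}.

\begin{observation}\label{skew}
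If $\Gamma$ has a $1$-Anosov representation into $\Sp_{2m}(\C)$, then $\bd\Gamma\smallsetminus\{w\}$ carries a skew function for every $w\in\bd\Gamma$.
\end{observation}

\begin{proof}
Let $\omega$ be the symplectic form. The hyperplane $\xi^{2m-1}(x)$ is the $\omega$-orthogonal of $\xi^1(x)$, since this holds at the attracting fixed points, which are dense. So $\omega$ pairs $\xi^1(x)$ and $\xi^1(y)$ non-trivially when $x\neq y$. Fix $0\neq v_0\in\xi^1(w)$, let $v(x)\in\xi^1(x)$ be the vector with $\omega(v(x),v_0)=1$, and put $h(x,y)=\omega(v(x),v(y))$.
\end{proof}

The last result of this section is the van Kampen--Flores argument, in the form we need.

\begin{proposition}\label{vk}
A non-planar finite graph carries no skew function.
\end{proposition}

\begin{proof}
By Kuratowski's theorem it suffices to treat $K=K_5$ and $K=K_{3,3}$. The deleted join of $K$ is the subspace of $K*K$ consisting of the two copies of $K$ and of the points $tx\oplus(1-t)y$ with $x,y$ in disjoint closed faces. Exchanging the two factors is a free involution of it. For both graphs the deleted join is homeomorphic to $S^3$ \cite[Ch.~5]{Mat}. If $h$ were a skew function on $K$, then
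$$tx\oplus(1-t)y\longmapsto\big(2t-1,\ t(1-t)h(x,y)\big)\in\R\times\C$$
would be continuous, odd and nowhere zero. This contradicts the Borsuk--Ulam theorem, which holds for any free involution of $S^3$.
\end{proof}

\section{Proofs}

\subsection{Symplectic representations}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\Gamma$ is non-elementary. By Selberg's lemma, the image of $\Gamma$ has a torsion-free subgroup $\Gamma_0$ of finite index. It is quasi-isometric to $\Gamma$, so it suffices to prove (i) and (ii) for $\Gamma_0$. We will only use that every proper subset of $\bd\Gamma_0\cong\bd\Gamma$ carries a skew function, which follows from Observation \ref{skew}.

(i) Suppose that $K\subset\bd\Gamma_0$ is a non-planar finite graph. Then $K\neq\bd\Gamma_0$, since otherwise its branch points would form a non-empty finite invariant set. So $K$ carries a skew function, contradicting Proposition \ref{vk}.

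By the theorems of Grushko and Stallings, $\Gamma_0=\Gamma_1*\cdots*\Gamma_r*F$ with $F$ free and each $\Gamma_i$ one-ended and quasiconvex. The components of $\bd\Gamma_0$ are points and translates of the sets $\bd\Gamma_i$. These contain neither $K_5$ nor $K_{3,3}$, so they are planar by Claytor's theorem.

(ii) By Theorem \ref{planar}, each $\Gamma_i$ has a finite index normal subgroup $\Gamma_i'$ which is convex cocompact Kleinian. The sphere $S^2$ carries no skew function $h$, because $z\mapsto h(z,-z)$ would contradict the Borsuk--Ulam theorem; this is the argument of \cite{PT}. Hence if some $\bd\Gamma_i$ is a $2$-sphere, then $\bd\Gamma_i=\bd\Gamma_0$, so $\Gamma_0=\Gamma_i$ and we are done.

Otherwise every $\Gamma_i'$ has a non-empty domain of discontinuity. The kernel of $\Gamma_0\to\prod_i\Gamma_i/\Gamma_i'$ has finite index. By Kurosh's theorem it is a free product of a finitely generated free group and finitely many conjugates of the $\Gamma'_i$. By Klein's combination theorem it is isomorphic to a convex cocompact Kleinian group.

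For the converse, a torsion-free convex cocompact subgroup of $\mathsf{PSL}_2(\C)$ lifts to $\SL_2(\C)$ \cite{Cul}. Its composition with $\Sym^{2m-1}:\SL_2(\C)\to\Sp_{2m}(\C)$ is Borel Anosov.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ext}]
If $\rho$ is $k$-Anosov, then $\wedge^k\rho$ is $1$-Anosov. For odd $k$, the group $\Sp_d(\C)$ preserves the symplectic form $\wedge^k\omega$ on $\wedge^k\C^d$, and $\SL_{2k}(\C)$ preserves the symplectic form $(u,v)\mapsto u\wedge v$ on $\wedge^k\C^{2k}$. Apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
By definition, the representation is $p$- and $2p$-Anosov, and $\xi^p(x)\oplus\xi^p(y)\oplus\xi^{d-2p}(w)=\C^d$ for distinct $x,y,w$. Fix $w$, and generators $U$ of $\wedge^{d-p}\xi^{d-p}(w)$ and $V$ of $\wedge^{d-2p}\xi^{d-2p}(w)$. Identify $\wedge^d\C^d$ with $\C$. For $x\neq w$, normalize $u(x)\in\wedge^p\xi^p(x)$ by $u(x)\wedge U=1$. Since $p$ is odd, $u(x)\wedge u(y)\wedge V$ is a skew function on $\bd\Gamma\smallsetminus\{w\}$, as observed in \cite{PT}. The proof of Theorem \ref{main} now applies unchanged.
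\end{proof}

\subsection{Gluing surfaces along a pentagon}
Let $\ell_1,\ldots,\ell_5$ be geodesics in $\HH^2$, indexed modulo $5$, with ten distinct endpoints and such that $\ell_i$ crosses $\ell_{i+1}$. Let $D_i$ be a closed half-plane bounded by $\ell_i$, and let $I_i\subset\bd\HH^2$ be its closed arc at infinity. Given a map $\xi$ from $\bd\HH^2$ to flags of type $\theta$ and elements $Z_1,\ldots,Z_5\in\SL_d(\C)$, consider the following conditions.
\begin{itemize}
\item[(T1)] $Z_i\xi(x)$ is transverse to $\xi(y)$ for all $i$, all $x\in\bd\HH^2\smallsetminus\bd\ell_i$ and all $y\in\bd\HH^2$.
\item[(T2)] $Z_i\xi(x)$ is transverse to $Z_j\xi(y)$ for all $i\neq j$, all $x\in I_i$ and all $y\in I_j$.
\end{itemize}

\begin{proposition}\label{glue}
Let $\Sigma$ be the deck group of a closed orientable hyperbolic surface, and suppose that the stabilizer of $\ell_i$ in $\Sigma$ is generated by an element $w_i\neq1$. Let $\tau:\Sigma\to G\subset\SL_d(\C)$ be $\theta$-Anosov with limit map $\xi$, and let $Z_i\in G$ commute with $\tau(w_i)$. If \textup{(T1)} and \textup{(T2)} hold, then there is a word hyperbolic group whose boundary contains a non-planar finite graph and which has a $\theta$-Anosov representation into $G$.
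\end{proposition}

\begin{proof}
\emph{Step 1: local models.} Let $Y_0$ be the space obtained from $\HH^2$ by attaching a new copy of $D_i$ along $\ell_i$, for each $i$. For $1\leq i\leq5$, let $Y_i$ be obtained from $\HH^2$ by attaching a single half-plane along $\ell_i$, namely a copy of the half-plane opposite to $D_i$. These six \emph{models} are $\mathrm{CAT}(-1)$ spaces.

Choose a bounded set $\Omega\subset\HH^2$ meeting each $\Sigma$-orbit once, and define $F:\HH^2\to G$ by $F=\tau(\gamma)$ on $\gamma\Omega$. Extend $F$ to each model as follows: if $\hat p\notin\ell_i$ is the copy of $p$ in the half-plane attached along $\ell_i$, then $F(\hat p)=Z_iF(p)$. We claim that there are a compact set $\mathcal K$ and $c,\mu>0$ such that, for all $p,q$ in one model and all $k\in\theta$,
\begin{equation}\label{model}
\gap_k\big(F(p)^{-1}F(q)\big)\geq ce^{\mu d(p,q)},\qquad F(p)^{-1}F(q)\in\mathcal K\ \text{ if }d(p,q)\leq1.
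\end{equation}
The second assertion holds because $F(z)^{-1}Z_iF(z)$ is bounded for $z\in\ell_i$, as $Z_i$ commutes with $\tau(w_i)$. The first is the Anosov property of $\tau$ when $p,q$ both lie in $\HH^2$ or both lie in one attached half-plane.

For the other cases, fix $o\in\HH^2$. Let $A,B\subset\HH^2$ and $Z\in\SL_d(\C)$ be such that $\xi(x)$ is transverse to $Z\xi(y)$ whenever $x,y\in\bd\HH^2$ are accumulation points of $A$ and $B$ respectively. Then there is $\epsilon>0$ such that
$$\big\|\wedge^k\big(F(p)^{-1}ZF(q)\big)\big\|\geq\epsilon\,\|\wedge^kF(p)^{-1}\|\,\|\wedge^kF(q)\|\qquad(p\in A,\ q\in B).$$
Otherwise, along some sequences $p_n,q_n$, the operators $\wedge^kF(p_n)^{-1}$ and $\wedge^kF(q_n)$, divided by their norms, converge to non-zero operators $P,Q$ with $P(\wedge^kZ)Q=0$. Neither is invertible, so we may assume that $p_n\to x$ and $q_n\to y$ in $\bd\HH^2$. The image of $Q$ is then the line $\wedge^k\xi^k(y)$. The kernel of $P$ consists of the $k$-vectors whose wedge product with $\wedge^{d-k}\xi^{d-k}(x)$ vanishes. This contradicts transversality.

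By \eqref{gapdef} and submultiplicativity of the norm, we deduce that for some $\epsilon',\epsilon''>0$,
\begin{equation}\label{product}
\gap_k\big(F(p)^{-1}ZF(q)\big)\geq\epsilon'\gap_{d-k}(F(p))\gap_k(F(q))\geq\epsilon''e^{\mu(d(o,p)+d(o,q))}.
\end{equation}
If the two points lie in the half-planes attached along $\ell_i$ and $\ell_j$, $i\neq j$, apply \eqref{product} with $A=D_i$, $B=D_j$ and $Z=Z_i^{-1}Z_j$, using (T2).

Suppose finally that one point lies in $\HH^2$ and the other in a half-plane attached along $\ell_i$. Translating both by a power of $w_i$ changes neither side of the inequality in \eqref{model}. So we may assume that the second point lies in the set $B$ of points projecting to a fixed compact segment of $\ell_i$. Apply \eqref{product} with $A=\HH^2$ and $Z=Z_i$, using (T1). In both cases the distance in the model is at most $d(o,p)+d(o,q)$ plus a constant, and \eqref{model} follows.

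Fix $L$ as in Lemma \ref{local} for $\mathcal K,c,\mu$ and all $k\in\theta$.

\smallskip
\emph{Step 2: a finite cover.} We find a finite index subgroup $\Sigma'\subset\Sigma$ with the following property.
\begin{itemize}
\item[$(*)$] Every closed ball of radius $L$ in $\HH^2$ has a $\Sigma'$-translate which, for each $i$, meets no line of the orbit $\Sigma'\ell_i$ other than $\ell_i$.
\end{itemize}
For large $n$, let $U(w_i^{n})$ and $U(w_i^{-n})$ be half-planes bounded by perpendiculars to $\ell_i$, such that $w_i^{\pm n}$ maps the exterior of $U(w_i^{\mp n})$ onto the interior of $U(w_i^{\pm n})$. We choose them to shrink to the endpoints of $\ell_i$ as $n\to\infty$. For $n$ large, these ten half-planes are at distance more than $L$ from each other, and $U(w_i^{\pm n})$ is at distance more than $L$ from $\ell_j$ for $j\neq i$. The $w_i^n$ then freely generate a group $H$, and the complement $E$ of the ten open half-planes is a fundamental domain for $H$.

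A line of $H\ell_i$ other than $\ell_i$ has the form $g_1\cdots g_r\ell_i$, where $g_1\cdots g_r$ is a non-empty reduced word with $g_r\neq w_i^{\pm n}$. We have $g_1^{-1}E\subset U(g_1^{-1})$, whereas $g_2\cdots g_r\ell_i$ is $\ell_i$ if $r=1$ and lies in $U(g_2)$ if $r>1$. So this line is at distance more than $L$ from $E$, and $(*)$ holds for $H$.

By Scott's theorem \cite{Sco}, $H$ lies in a finite index subgroup $\Sigma'$ such that the closed $L$-neighborhood of the five closed geodesics in $H\backslash\HH^2$ embeds in $S:=\Sigma'\backslash\HH^2$. If a ball of radius $L$ meets $\gamma\ell_i$ and $\gamma'\ell_j$ with $\gamma,\gamma'\in\Sigma'$, then $\gamma^{-1}\gamma'\in H$. Hence $(*)$ holds for $\Sigma'$. In particular, the $\ell_i$ project to distinct simple closed geodesics $c_i\subset S$, and distinct lifts of $c_i$ are at distance more than $2L$.

\smallskip
\emph{Step 3: the group and the representation.} Let $S_i$ be a copy of $S$, and let $P_i$ be a copy of $S$ cut open along $c_i$. Glue to $c_i\subset S$ the boundary component of $P_i$ along which $P_i$ lies on the side of $D_i$. Glue the other boundary component to $c_i\subset S_i$. Let $X$ be the connected component containing $S$ of the resulting space.

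The space $X$ is compact and locally $\mathrm{CAT}(-1)$. It has no free faces, so its geodesics extend indefinitely \cite[Ch.~II.5 and II.11]{BH}. Hence $\Gamma=\pi_1(X)$ is word hyperbolic, with boundary $\bd\widetilde X$. The universal cover $\widetilde X$ is a tree-like union of \emph{planes}, covering $S$ or some $S_i$, and \emph{pages}, covering components of the $P_i$.

The representation $\tau$ defines a flat $G$-bundle on $S$, and $F$ defines a (discontinuous) section of it. Pull both back to each $S_i$ and $P_i$. Since $Z_i$ commutes with the holonomy around $c_i$, it defines a flat automorphism of the bundle over $c_i$. Use this automorphism to glue the bundle over $P_i$ to the bundles over $S$ and $S_i$. On the gluing curves, keep the section coming from the closed surface. We obtain a flat bundle on $X$ with a section, that is, a representation $\rho:\Gamma\to G$ and a $\rho$-equivariant map $\Phi:\widetilde X\to G$.

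Consider a geodesic segment of length at most $L$ in $\widetilde X$. Either it lies in the interior of a page, which is a convex subset of $\HH^2$, or it lies in a ball of radius $L$ centered on a plane. Such a ball meets no other plane, and by $(*)$ it is isometric to a ball in one of the models. In both cases the identification carries $\Phi$ to a left translate of $F$.

Therefore, for every bi-infinite geodesic $\sigma$ in $\widetilde X$, the sequence $A_n=\Phi(\sigma(n-1))^{-1}\Phi(\sigma(n))$ satisfies the hypothesis of Lemma \ref{local}, by \eqref{model}. Fix $x_0\in\widetilde X$ and apply the lemma to a geodesic through $x_0$ and $\gamma x_0$. We find that $\gap_k(\Phi(x_0)^{-1}\rho(\gamma)\Phi(x_0))$ grows uniformly exponentially in $d(x_0,\gamma x_0)$, for all $k\in\theta$. So $\rho$ is $\theta$-Anosov.

\smallskip
\emph{Step 4: the boundary.} Take a plane covering $S$ and the five pages attached to it along $\ell_1,\ldots,\ell_5$. Along every other boundary line of these pages, add one half of the plane attached there. This completes each of the five pages to a hyperbolic half-plane, and gives a convex copy of $Y_0$ in $\widetilde X$.

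So $\bd\Gamma$ contains $\bd Y_0$, which is a circle with five disjoint chords, the endpoints of the $i$-th and $(i+1)$-st chords being linked. In an embedding into $S^2$, each chord would lie on one of the two sides of the circle, and consecutive chords would lie on opposite sides. This is impossible since $5$ is odd.
\end{proof}

\subsection{Transverse pentagons}
Put $\vartheta=2\arctan\frac32$, so that $\frac\pi2<\vartheta<\pi$. Let $\ell_1,\ldots,\ell_5$ extend the sides of the regular hyperbolic pentagon with interior angles $\pi-\vartheta$. Let $D_i$ be the half-plane bounded by $\ell_i$ which does not contain the pentagon. Then $D_{i+1}$ is the image of $D_i$ under a rotation by $\pm\vartheta$ about their common vertex. Since the pentagon has acute angles, $I_i\cap I_j=\emptyset$ for non-adjacent sides.

\begin{proposition}\label{pentagon}
Let $\iota:\SL_2(\C)\to G$ and $\theta$ be one of the following:
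\begin{itemize}
\item[(A)] $\iota=\Sym^3$, $G=\SL_4(\C)$, $\theta=\{1,2,3\}$;
\item[(B)] $\iota=\Sym^2$, $G=\SL_3(\C)$, $\theta=\{1,2\}$;
\item[(C)] $\iota=\Sym^1\oplus\Sym^1$, $G=\Sp_4(\C)$, $\theta=\{2\}$.
\end{itemize}
Let $\xi$ be the limit map of the restriction of $\iota$ to a cocompact lattice of $\SL_2(\R)$. There are $Z_i\in G$, commuting with the images of the translations along $\ell_i$, which satisfy \textup{(T1)} and \textup{(T2)}.
\end{proposition}

\begin{proof}[Proof in cases \textup{(B)} and \textup{(C)}]
Up to conjugacy, $\iota(\SL_2(\R))$ lies in $\mathsf{SU}(2,1)$, respectively in $\mathsf{Sp}(1,1)\cong\mathsf{Spin}(4,1)$. It preserves a totally geodesic real plane $\HH^2$ in $\HH^2_\C$, respectively in $\HH^4$. Distinct ideal points of these rank one spaces correspond to transverse flags of type $\theta$.

Let $n_i$ be the unit normal field of $\ell_i$ pointing into $D_i$. We choose $Z_i$ to fix $\ell_i$ pointwise and to send $n_i$ to a field $\nu_i$ orthogonal to $\HH^2$. In $\HH^2_\C$ we take $\nu_i=\sqrt{-1}\,n_i$. In $\HH^4$ we take the restrictions of five distinct parallel unit normal fields of $\HH^2$. Then $Z_i$ commutes with the translations along $\ell_i$, and $\nu_i\neq\nu_j$ wherever $\ell_i$ meets $\ell_j$.

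The plane $Z_i\HH^2$ is swept out by the geodesics orthogonal to $\HH^2$ in the directions $\pm\nu_i$, and $Z_iD_i$ by the rays in the directions $\nu_i$. Distinct rays orthogonal to $\HH^2$ have distinct endpoints, none of which lies in $\bd\HH^2$. This gives (T1) and (T2).
\end{proof}

\begin{proof}[Proof in case \textup{(A)}]
We let the $Z_i$ degenerate so that the arcs $Z_i\xi(I_i)$ break into pieces of projective lines, on which transversality can be checked by hand. This use of Newton polygons is borrowed from Viro's patchworking.

\smallskip
\emph{Coordinates.} Identify $s\in\R\cup\{\infty\}=\bd\HH^2$ with the line spanned by $(1,s)$. For $g\in\SL_2(\R)$ put $\beta_g(s,t)=\det\big((1,s),g(1,t)\big)$. In a suitable basis $e_0,\ldots,e_3$, with $v(s)=\sum_is^ie_i$, we have
$$\xi^1(s)=[v(s)],\qquad\xi^2(s)=[v(s)\wedge v'(s)],\qquad\xi^3(s)=v(s)^\perp.$$
Here $\perp$ refers to the invariant symplectic form $\omega$ with $\omega(v(s),v(t))=(t-s)^3$. Writing $e_{ij}=e_i\wedge e_j$, we have $v(s)\wedge v'(s)=\sum_is^if_i$, where
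$$(f_0,\ldots,f_4)=(e_{01},\ 2e_{02},\ 3e_{03}+e_{12},\ 2e_{13},\ e_{23}).$$
By equivariance,
\begin{equation}\label{coeff}
\sum_{i,j}\omega(e_i,\iota(g)e_j)\,s^it^j=\beta_g(s,t)^3,\qquad\sum_{i,j}\big(f_i\wedge\iota(g)f_j\big)\,s^it^j=\beta_g(s,t)^4.
\end{equation}

Fix $\eta=\frac1{10}$. For $\epsilon>0$ put
$$a=e^{i\eta},\qquad b=\epsilon e^{i\eta},\qquad c=e^{-3i\eta},$$
and let $Z\in\SL_4(\C)$ be a scalar multiple of $\operatorname{diag}(1,a,ab,abc)$. Choose $g_i\in\SL_2(\R)$ with $g_i[0,\infty]=I_i$, and set $Z_i=\iota(g_i)Z\iota(g_i)^{-1}$. This element does not depend on the choice of $g_i$, and it commutes with the translations along $\ell_i$. We show that (T1) and (T2) hold for small $\epsilon$.

\smallskip
\emph{The limit curves.} A direct computation gives
\begin{align*}
Z\xi^1(s)&=[e_0+as\,e_1+abs^2e_2+abcs^3e_3],\\
Z\xi^3(s)&=[e_0+cs\,e_1+bcs^2e_2+abcs^3e_3]^\perp,\\
Z\xi^2(s)&=[f_0+bs\,f_1+bs^2(3c\,e_{03}+a\,e_{12})+abcs^3f_3+ab^2cs^4f_4].
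\end{align*}
In the first two lines the coefficients have sizes $1,s,\epsilon s^2,\epsilon s^3$. In the third they have sizes $1,\epsilon s,\epsilon s^2,\epsilon s^3,\epsilon^2s^4$. The vertices of the Newton polygons are at the exponents $0,1,3$ and $0,3,4$, and the other terms lie strictly off the polygons.

Consequently, as $\epsilon\to0$, the arcs $Z\xi^1([0,\infty])$, $Z\xi^3([0,\infty])^\perp$ and $Z\xi^2([0,\infty])$ accumulate only on the following curves $C_1$, $C_3$ and $C_2$. Each consists of two segments, on which $|x|$ ranges over $[0,\infty]$:
$$\begin{array}{c|ll|ll}
&\multicolumn{2}{c|}{\text{first segment}}&\multicolumn{2}{c}{\text{second segment}}\\\hline
C_1&[e_0+xe_1],&\arg x=\eta&[e_1+xe_3],&\arg x=-2\eta\\
C_3&[e_0+xe_1],&\arg x=-3\eta&[e_1+xe_3],&\arg x=2\eta\\
C_2&[f_0+xf_3],&\arg x=-\eta&[f_3+xf_4],&\arg x=\eta
\end{array}$$

\smallskip
\emph{Condition \textup{(T1)}.} We must show that $Z\xi(s)$ is transverse to $\xi(t)$ for $s\neq0,\infty$. For $t\in\{0,\infty\}$ this holds because $Z$ fixes $\xi(t)$. Otherwise we may scale $s$ and $t$ by a common non-zero real number, since $Z$ commutes with diagonal matrices. So we may assume that $s>0$ and $t=\pm1$.

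The pairings of $v(\pm1)$ with the $e_i$, and of $v(\pm1)\wedge v'(\pm1)$ with the $f_i$, are real and non-zero. The parameter $x$ of each segment is non-real except at its endpoints. So the pairings do not vanish on $C_1$, $C_3$ or $C_2$. By compactness, (T1) holds for small $\epsilon$.

\smallskip
\emph{Condition \textup{(T2)}.} Let $g=g_i^{-1}g_j$ with $i\neq j$. By compactness it suffices to show that $\omega(\,\cdot\,,\iota(g)\,\cdot\,)$ has no zero on $C_1\times C_3$ or on $C_3\times C_1$, and that $\,\cdot\wedge\iota(g)\,\cdot\,$ has no zero on $C_2\times C_2$.

Let $M$ be the matrix of coefficients of $s^kt^l$ in $\beta_g^3$, for $k,l\in\{0,1,3\}$. Let $N$ be the corresponding matrix for $\beta_g^4$, with $k,l\in\{0,3,4\}$. By \eqref{coeff}, on a product of two segments with parameters $x,y$, the pairing equals
$$p+qx+ry+uxy,\qquad\text{where }\begin{pmatrix}p&r\\q&u\end{pmatrix}$$
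is the corresponding block of two consecutive rows and two consecutive columns of $M$ or $N$.

Suppose that $p,q,r,u$ are real and non-zero. There is then no zero with $x$ or $y$ in $\{0,\infty\}$, because the other variable lies on a non-real ray. There is no other zero in each of the following cases.
\begin{itemize}
\item[(a)] \emph{$p,q,r,u$ have the same sign.} The four terms lie in an open half-plane, as $6\eta<\frac\pi2$.
\item[(b)] \emph{$(pu-qr)\operatorname{Im}x\operatorname{Im}y<0$.} At a zero we would have $y=-\frac{p+qx}{r+ux}$, whose imaginary part has the sign of $(pu-qr)\operatorname{Im}x$.
\item[(c)] \emph{$\arg x=\arg y=\varphi$ and $pu<0$.} After multiplication by $e^{-i\varphi}$, the imaginary part of the expression is $(u|xy|-p)\sin\varphi\neq0$.
\end{itemize}

If the two sides are not adjacent, then $I_i\cap I_j=\emptyset$, so the homogeneous form of $\beta_g$ has no zero on $[0,\infty]^2$. Its four coefficients are therefore non-zero and of one sign. The same is then true of the entries of $M$, and of those of $N$, and (a) applies to every block.

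If the sides are adjacent, we may exchange $i$ and $j$ if necessary and choose $g_i,g_j$ so that $g$ is the rotation matrix of angle $\vartheta/2$. Then $\beta_g$ is a positive multiple of $3-2s+2t+3st$. Up to positive factors,
$$M=\begin{pmatrix}27&54&8\\-54&9&36\\-8&36&27\end{pmatrix},\qquad N=\begin{pmatrix}81&96&16\\-96&-108&216\\16&-216&81\end{pmatrix}.$$

Consider $M$, for both $C_1\times C_3$ and $C_3\times C_1$. Its two right-hand blocks have positive entries, so (a) applies. Its upper left block has positive determinant, and $(\arg x,\arg y)$ is $(\eta,-3\eta)$ or $(-3\eta,\eta)$, so (b) applies. Its lower left block has negative determinant, and $(\arg x,\arg y)$ is $(-2\eta,-3\eta)$ or $(2\eta,\eta)$, so (b) applies again.

Consider $N$. For its upper left and lower right blocks we have $\arg x=\arg y$ and $pu=-81\cdot108$, so (c) applies. The other two blocks have determinant $96\cdot216+108\cdot16>0$, and $\arg x=-\arg y$, so (b) applies. This proves (T2).
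\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem \ref{examples}]
Fix a closed orientable hyperbolic surface, with holonomy $j_0:\Sigma\to\SL_2(\R)$, and take the data of Proposition \ref{pentagon} in all three cases.

We first perturb these data. Replace $D_i$ by $h_iD_i$ and $Z_i$ by $\iota(h_i)Z_i\iota(h_i)^{-1}$, where $h_i\in\SL_2(\R)$ is close to the identity. This preserves (T1), and it preserves (T2) by compactness. The pairs of fixed points of elements of $\Sigma$ are dense in $\bd\HH^2\times\bd\HH^2$. So we may assume that each $\ell_i$ is the axis of a primitive element $w_i\in\Sigma$.

Next let $j:\Sigma\to\SL_2(\C)$ be close to $j_0$. Choose $h_i\in\SL_2(\C)$ close to the identity and carrying the eigenlines of $j_0(w_i)$ to those of $j(w_i)$. The element $Z_i$ commutes with the image under $\iota$ of the complex torus containing $j_0(w_i)$, since this torus is the Zariski closure of $\langle j_0(w_i)\rangle$. Hence $\iota(h_i)Z_i\iota(h_i)^{-1}$ commutes with $\iota(j(w_i))$. By $w_i$-invariance, (T1) need only be checked for $x$ in a fixed compact subset of $\bd\HH^2\smallsetminus\bd\ell_i$. By continuity of limit maps, (T1) and (T2) therefore hold for $\iota\circ j$ and these conjugates, for all $j$ in a neighborhood of $j_0$.

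Write $d=4q+e$ with $0\leq e\leq3$. If $q\geq1$, choose $j_1,\ldots,j_q$ in this neighborhood as in Lemma \ref{chain}.

\smallskip
\emph{The case $G=\SL_d(\C)$.} Let
$$\tau=\Sym^3j_1\oplus\cdots\oplus\Sym^3j_q\oplus\tau',$$
where $\tau'$ is trivial of dimension $e$ if $e\leq2$, and $\tau'=\Sym^2j_0$ if $e=3$. Up to a factor $2$, the positive logarithms of the moduli of the eigenvalues of $\tau(\gamma)$, $\gamma\neq1$, are
$$3\lambda_1>\cdots>3\lambda_q>(2\lambda_0)>\lambda_1>\cdots>\lambda_q,$$
where the term in parentheses is present only if $e=3$. The others are their negatives, together with $0$. The value $0$ has multiplicity $0,1,2,1$ for $e=0,1,2,3$ respectively.

By Lemma \ref{chain}, all differences between consecutive terms are at least a fixed positive multiple of $\lambda_0(\gamma)$, except for the middle one when $e=2$. So $\tau$ is $\theta$-Anosov, where $\theta=\{1,\ldots,d-1\}$ if $e\neq2$, and $\theta=\{1,\ldots,d-1\}\smallsetminus\{\frac d2\}$ if $e=2$.

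\smallskip
\emph{The case $G=\Sp_d(\C)$.} Now $e\in\{0,2\}$. Let $\tau$ be the $\omega$-orthogonal sum of the representations $j_r\oplus j_r$ of case (C), for $1\leq r\leq q$, and of a trivial representation of dimension $e$. By Lemma \ref{chain}, $\tau$ is $\theta$-Anosov, where $\theta$ is the set of even indices.

\smallskip
In both cases $\theta$ contains every index which is not symplectic for $G$. For $k\in\theta$, the subspace $\xi^k(x)$ is a direct sum of limit subspaces of the summands of $\tau$, possibly zero or the whole summand, of dimensions independent of $x$. This holds at attracting fixed points by the ordering of the eigenvalues, and hence everywhere by continuity. Since each summand has a spectrum symmetric under inversion, $\xi^k$ and $\xi^{d-k}$ have complementary dimensions in each summand. Thus transversality can be checked one summand at a time.

Let $Z_i\in G$ be block diagonal, equal to the element constructed above on each non-trivial summand and to the identity on the trivial one. Then $Z_i$ commutes with $\tau(w_i)$, and (T1) and (T2) hold. The theorem follows from Proposition \ref{glue}.
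\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
If $\theta$ contains a symplectic index, apply Corollary \ref{ext}. If it does not, then $d\geq3$ and Theorem \ref{examples} applies. The group it provides is not virtually Kleinian, because the boundary of a convex cocompact Kleinian group is homeomorphic to its limit set in $S^2$. Finally, $\SL_d(\C)$ has a symplectic index exactly when $d\equiv2\pmod4$.
\end{proof}

\end{document}
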